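\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\piv}{\operatorname{piv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[A multiplier theorem without doubling]{H\"ormander-type multiplier theorem
for degenerate elliptic operators without the doubling condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-\Delta_x-\sum_{j,k}a_{jk}(x)\partial_{y_j}\partial_{y_k}$ on
$\R^n\times\R^m$, where $a(x)$ is an arbitrary locally integrable positive
semidefinite matrix. We prove that $F(L)$ is bounded on $L^p$, $1<p<\infty$,
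under a H\"ormander condition of finite order, and on $L^1$ if $F$ also has
compact support. Neither the order nor the constants depend on $a$. The order is
$O(mn)$, and for $m,n\ge2$ this magnitude is necessary on $L^1$. For diagonal $a$
the Euclidean order $(n+m)|1/p-1/2|$ suffices on $L^p$.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

Fix integers $n,m\ge1$ and put $d=n+m$. By a \emph{coefficient} we mean a locally
integrable function $a$ on $\R^n$ whose values are real symmetric positive
semidefinite $m\times m$ matrices. On $\R^n_x\times\R^m_y$, with Lebesgue measure,
consider
\begin{equation}\label{defL}
L=L_a=-\Delta_x-\sum_{j,k=1}^m a_{jk}(x)\,\partial_{y_j}\partial_{y_k}.
\end{equation}
To be precise, for $\eta\in\R^m$ let $H_\eta$ be the self-adjoint operator on
$L^2(\R^n)$ given by the form $\int(|\nabla u|^2+\ip{a\eta}{\eta}|u|^2)\,dx$ on
its maximal domain. Then $L$ is defined by
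$$\mathcal F_y(F(L)f)(\cdot,\eta)=F(H_\eta)\,\mathcal F_yf(\cdot,\eta),$$
where $F$ is a bounded Borel function and $\mathcal F_y$ is the Fourier transform
in $y$. The $H_\eta$ are injective, so the value $F(0)$ plays no role.

The choice $a=|x|^{2\sigma}I$ gives the Baouendi--Grushin operators. The choice
$a(x)=e^{M(x)}b\,e^{M(x)^{\top}}$, with $b\ge0$ and $M$ a linear map into a space
of commuting matrices, gives left-invariant sub-Laplacians on the groups
$\R^m\rtimes\R^n$, which often have exponential growth. A coefficient may also
vanish to infinite order or on an open set, and its rank and range may vary
measurably with $x$. In general the control distance of $L$ is neither doubling
nor finite.

Let $W^s_2$ and $C^s$ be the Sobolev and H\"older--Zygmund spaces on $\R$. Fix
$0\le\psi\in C_c^\infty(1/2,2)$ with $\int\psi(\la)\,d\la/\la=1$ and set
$$\|F\|_{2,s}=\sup_{r>0}\|\psi(\cdot)F(r\,\cdot)\|_{W^s_2},\qquad
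\|F\|_{\infty,s}=\sup_{r>0}\|\psi(\cdot)F(r\,\cdot)\|_{C^s}.$$
The second norm is equivalent to $\|F\circ\exp\|_{C^s}$. Multipliers are taken to
be continuous on $(0,\infty)$, and suprema of families of functions are understood
in the lattice sense. Denote
$$\kappa=(m+1)(n+2)+2m.$$
We prove three theorems.

\begin{thm}\label{A}
Let $s>\kappa+1/2$ and $1<p<\infty$. There are constants $C=C(n,m,s)$ and
$C_p=C(n,m,s,p)$ such that the following holds for every coefficient $a$.
\begin{enumerate}[\rm(a)]
\item If $F\in W^s_2$ is supported in $[-4,4]$, then
$$\sup_{r>0}\|F(rL)\|_{1\to1}\le C\|F\|_{W^s_2},\qquad
\Big\|\sup_{r>0}|F(rL)f|\Big\|_p\le C_p\|F\|_{W^s_2}\|f\|_p.$$
\item If $\|F\|_{2,s}<\infty$, then $\|F(L)\|_{p\to p}\le C_p\|F\|_{2,s}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
Assume that for some $c_0\in(0,1]$
\begin{equation}\label{diag}
\ip{a(x)\eta}{\eta}\ge c_0\sum_{i=1}^m a_{ii}(x)\eta_i^2,
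\qquad x\in\R^n,\ \eta\in\R^m,
\end{equation}
as is the case for every diagonal coefficient. If $1<p<\infty$ and
$s>d\,|1/p-1/2|$, then
$$\|F(L)\|_{p\to p}\le C\|F\|_{\infty,s},\qquad C=C(n,m,s,p,c_0).$$
\end{thm}

\begin{thm}\label{C}
Let $n,m\ge2$. There is a bounded $C^\infty$ coefficient $a$ for which the estimate
$$\|F(L_a)\|_{1\to1}\le C\|F\|_{W^s_2},\qquad F\in C_c^\infty(1,3),$$
fails whenever $0\le s<(mn+m-1)/2$.
\end{thm}

\begin{remark}
The order in Theorem \ref{B} cannot be lowered for any $p$, as $a=I$ and
$F(\la)=\la^{iu}$ show. For $n,m\ge2$, Theorems \ref{A} and \ref{C} determine the
best order in the $L^1$ estimate up to an absolute factor, and show that it exceeds
$d/2$. We do not find its exact value. We make no claim about weak type $(1,1)$,
nor about replacing $\|F\|_{\infty,s}$ by $\|F\|_{2,s}$ in Theorem \ref{B}.
\end{remark}

Multiplier theorems of finite order are usually derived from the doubling
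condition and Gaussian heat kernel bounds, see \cite{DOS}. Robinson and Sikora
\cite{RS} verified these hypotheses for $a=VI$, with $V$ comparable to a power of
$|x|$ near zero and near infinity. Their order grows with the exponents. The order
$d/2$, with weak type $(1,1)$ and $L^2$-Sobolev norms, is known for $V=|x|^2$
\cite{MS,MMu}, for certain sums $\sum V_j(x_j)$ under restrictions on the
dimensions \cite{CS,DM1}, and for regular doubling single wells when $n=m=1$
\cite{DM2,DM3}. It was recently reached on the Engel group \cite{HY}, whose
sub-Laplacian also has the form \eqref{defL}.

Without doubling, the known results for \eqref{defL} rely on a group or hypergroup
structure. See \cite{HS,MP} for $a=e^{2x}I$ and its relatives. The closest
precedent of Theorem \ref{A} is Hebisch's $L^1$ theorem \cite{He} for compactly
supported multipliers on a family of metabelian groups. On some other solvable
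groups no finite order suffices \cite{ChM}. For general degenerate operators, ter
Elst and Ouhabaz \cite{EO} obtained multiplier theorems after a cut-off to the
region of ellipticity.

This leaves the problem of whether $L_a$ needs any geometric hypothesis in order
to have a multiplier theorem of finite order. Within the class of \cite{RS},
Dall'Ara and Martini \cite{DM2} asked whether the order is independent of the
coefficient. We have not seen the question posed for general matrices, and we know
of no earlier theorem of any finite order that covers all smooth $a\ge0$, even for
$n=m=1$. Theorem \ref{A} shows that no hypothesis is needed.

Our starting point is the method of Dziuba\'nski, Preisner, and Wr\'obel
\cite[Section 2]{DPW} for the multivariate Hankel transform. They split off a heat
factor, expand the rest of the multiplier by Fourier inversion, and bound the
resulting oscillating kernels polynomially in weighted norms. The derivatives lost
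on the way are recovered by interpolation with the Plancherel estimate, following
Mauceri and Meda \cite{MM}. We apply this scheme to the commuting operators $L$,
$\partial_{y_1},\dots,\partial_{y_m}$, using the family $\exp(ite^{-L})$ as in
\cite{Di,Ch}. This gives Theorem \ref{B}.

For a general matrix no single weight in $y$ is available. The new step is to let
the Brownian path choose it: among any number of heat steps we select at most $m$
whose covariances dominate all the others. The selection is Gaussian elimination
with partial pivoting, and we sum over the selected steps in the manner of Clarkson
and Shor \cite{ClS}. The passage from pointwise bounds to $L^p$ is Stein's
$g$-function argument \cite[Chapter IV]{St1}. Theorem \ref{C} uses the
homogenization method of Cioranescu and Murat \cite{CM}.

\section{Auxiliary estimates}

In Sections 2--4 we assume that $a$ is Borel and that
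\begin{equation}\label{reg}
\eps I\le a(x)\le NI\qquad\text{for some }0<\eps<N<\infty.
\end{equation}
No constant will depend on $\eps$ or $N$, so nothing is lost. Indeed, replace $a$
by $a\mathbf 1_{\{\|a\|\le N\}}+\eps I$, which preserves \eqref{diag}, and let
$\eps\to0$ and then $N\to\infty$. By monotone convergence of forms \cite{Si1}, the
operators $H_\eta$ converge in the strong resolvent sense. Hence $F(L)f$ converges
in $L^2$ whenever $F$ is bounded and continuous on $(0,\infty)$. The estimates of
Theorems \ref{A} and \ref{B} pass to the limit by Fatou's lemma.

Let $g(x)=(4\pi)^{-n/2}e^{-|x|^2/4}$. For a positive definite matrix $\Sigma$ let
$\gamma_\Sigma$ be the Gaussian density on $\R^m$ with Fourier transform
$e^{-\ip{\Sigma\eta}{\eta}}$. A \emph{marked matrix} is a pair $\sigma=(\Sigma,u)$
with $\Sigma$ positive definite and $u\in[0,1]$. The mark $u$ serves only to break
ties.

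Let $\omega$ be the Brownian bridge associated with $\Delta$ that goes from $x$ to
$x'$ in unit time, and let $u$ be independent of $\omega$ and uniform on $[0,1]$.
Define $\nu_{x,x'}$ to be $g(x-x')$ times the law of
$(\int_0^1a(\omega_\tau)\,d\tau,u)$. Time reversal gives $\nu_{x,x'}=\nu_{x',x}$.
By the Feynman--Kac formula \cite{Si2}, $P_\eta=e^{-H_\eta}$ has the kernel
\begin{equation}\label{FK}
P_\eta(x,x')=\int e^{-\ip{\Sigma\eta}{\eta}}\,\nu_{x,x'}(d\sigma).
\end{equation}
Consequently, for $\rho>0$,
\begin{equation}\label{heat}
e^{-L_{\rho a}}\quad\text{has the kernel}\quad
\int\gamma_{\rho\Sigma}(y-y')\,\nu_{x,x'}(d\sigma).
\end{equation}
The dilation of $(x,y)$ by $\sqrt r$ conjugates $rL_a$ to $L_{a(\sqrt r\,\cdot)}$.
Thus $e^{-rL}$ is a symmetric Markov semigroup. With $\varphi(\la)=\la e^{-\la}$,
Stein's theorems \cite[Chapters III and IV]{St2} give
\begin{equation}\label{stein}
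\Big\|\sup_{r>0}|e^{-rL}f|\Big\|_p+
\Big\|\Big(\int_0^\infty|\varphi(rL)f|^2\frac{dr}r\Big)^{1/2}\Big\|_p
\le C_p\|f\|_p,\qquad1<p<\infty,
\end{equation}
where $C_p$ depends on $p$ only.

For $t\in\R$ we always write $T=1+\lfloor|t|\rfloor$.

\begin{lem}\label{unit}
Let $Q_\eta(x,x')$ be real symmetric kernels on $\R^n$, smooth in $\eta$ on an open
set $U\subset\R^m$, such that
\begin{equation}\label{hyp}
|\partial_\eta^\alpha Q_\eta(x,x')|\le c_\alpha\,g(x-x')\qquad
\text{for all }\alpha,\eta,x,x'.
\end{equation}
Let $R_{t,\eta}$ and $N_{t,\eta}$ be the kernels of $e^{itQ_\eta}-I$ and
$Q_\eta e^{itQ_\eta}$, defined at every point by the exponential series. Then for
all $x,x'\in\R^n$ and $\eta\in U$,
\begin{align}
|(x-x')^{\alpha'}\partial^\alpha_\eta R_{t,\eta}(x,x')|
&\le CT^{2+|\alpha|+|\alpha'|},\label{point}\\
\|(x-\cdot)^{\alpha'}\partial^\alpha_\eta N_{t,\eta}(x,\cdot)\|_{L^2(\R^n)}
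&\le CT^{|\alpha|+|\alpha'|}.\label{row}
\end{align}
The constant depends only on $n,m,\alpha,\alpha'$ and the constants in \eqref{hyp}.
\end{lem}

\textbf{Proof.} For $\xi\in\R^n$ let $\mathsf Q=\mathsf Q_{\xi,\eta}$ have the
kernel $e^{i\ip{\xi}{x-x'}}Q_\eta(x,x')$. This operator is self-adjoint, being the
conjugate of $Q_\eta$ by $e^{i\ip{\xi}{x}}$. Every derivative of its kernel in
$(\xi,\eta)$ is bounded by a polynomial in $|x-x'|$ times $g(x-x')$. Hence
$\mathsf Q$, as an operator on $L^2$, and its rows and columns, as elements of
$L^2$, are smooth in $(\xi,\eta)$ with bounded derivatives. Duhamel's formula
$$\partial e^{it\mathsf Q}
=i\int_0^te^{i(t-\tau)\mathsf Q}(\partial\mathsf Q)e^{i\tau\mathsf Q}\,d\tau$$
shows by induction that the derivatives of $e^{it\mathsf Q}$ of order $k$ have norm
at most $C_kT^k$. Now differentiate, at $\xi=0$, the identities
\begin{align*}
e^{i\ip{\xi}{x-x'}}R_{t,\eta}(x,x')&=it\mathsf Q(x,x')
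-\int_0^t(t-\tau)\int\mathsf Q(x,z)
\big[e^{i\tau\mathsf Q}\mathsf Q(\cdot,x')\big](z)\,dz\,d\tau,\\
e^{i\ip{\xi}{\cdot-x}}N_{t,\eta}(\cdot,x)&=e^{it\mathsf Q}\mathsf Q(\cdot,x).
\end{align*}
The first gives \eqref{point}. The second gives \eqref{row}, because $N_{t,\eta}$
is symmetric. $\square$

\medskip
We next describe the selection. For $\theta\in\R^m\setminus\{0\}$ write
$(\Sigma,u)\prec_\theta(\Sigma',u')$ if $(\ip{\Sigma\theta}{\theta},u)$ strictly
precedes $(\ip{\Sigma'\theta}{\theta},u')$ in the lexicographic order. Let
$\mathcal X$ be a finite nonempty set of marked matrices with distinct marks. For
$j=1,\dots,m$ define recursively:
\begin{itemize}
\item $\theta_j$ as the vector in $e_j+\operatorname{span}(e_1,\dots,e_{j-1})$
with $\ip{\Sigma^i\theta_j}{\theta_i}=0$ for all $i<j$;
\item $\sigma^j=(\Sigma^j,u^j)$ as the $\prec_{\theta_j}$-largest element of
$\mathcal X$.
\end{itemize}
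The vector $\theta_j$ exists and is unique. Indeed, on writing
$\theta_j=e_j+\sum_{k<j}c_k\theta_k$ we obtain a triangular system with the
positive diagonal entries $\ip{\Sigma^i\theta_i}{\theta_i}$. An element of
$\mathcal X$ may be selected more than once. Put
$$\piv\mathcal X=\{\sigma^1,\dots,\sigma^m\},\qquad
\mathcal D(\mathcal X)=\{\sigma:\ \sigma\prec_{\theta_j}\sigma^j
\text{ for }j=1,\dots,m\}.$$

\begin{lem}\label{pivot}
Let $\mathcal Y$ be a nonempty subset of $\mathcal X$.
\begin{enumerate}[\rm(a)]
\item $\piv\mathcal X=\mathcal Y$ if and only if $\piv\mathcal Y=\mathcal Y$ and
$\mathcal X\setminus\mathcal Y\subset\mathcal D(\mathcal Y)$.
\item If $S$ is the sum of the matrices in $\mathcal Y$, then $\Sigma\le4^mS$ for
every $(\Sigma,u)\in\mathcal D(\mathcal Y)$.
\end{enumerate}
\end{lem}

\textbf{Proof.} (a) Suppose that $\piv\mathcal X=\mathcal Y$. In each round the
winner in $\mathcal X$ belongs to $\mathcal Y$, so it also wins in $\mathcal Y$. By
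induction on $j$ the two sets produce the same $\theta_j$ and $\sigma^j$, and both
conditions follow. Conversely, under these conditions each winner in $\mathcal Y$
beats all of $\mathcal X\setminus\mathcal Y$, and the same induction applies.

(b) Run the selection for $\mathcal Y$ and put
$\vartheta_j=\theta_j/\ip{\Sigma^j\theta_j}{\theta_j}^{1/2}$. These vectors form a
basis. Since $\sigma^k$ wins round $k$, we have
$\ip{\Sigma^j\vartheta_k}{\vartheta_k}\le1$ and
$\ip{\Sigma\vartheta_k}{\vartheta_k}\le1$. For $\eta=\sum c_k\vartheta_k$,
$$\ip{\Sigma^j\eta}{\vartheta_j}
=c_j+\sum_{k<j}c_k\ip{\Sigma^j\vartheta_k}{\vartheta_j}.$$
By the Schwarz inequality the left side has modulus at most
$\ip{S\eta}{\eta}^{1/2}$, and $|\ip{\Sigma^j\vartheta_k}{\vartheta_j}|\le1$.
Therefore $|c_j|\le2^{j-1}\ip{S\eta}{\eta}^{1/2}$, and
$\ip{\Sigma\eta}{\eta}^{1/2}\le\sum|c_j|\le2^m\ip{S\eta}{\eta}^{1/2}$. $\square$

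\medskip
The last lemma converts pointwise bounds into $L^p$ bounds. Fix an even real
$\chi\in C_c^\infty(\{1/2<|\tau|<2\})$ with
$\sum_{k\in\mathbb Z}\chi(2^{-k}\tau)^3=1$ for $\tau\ne0$. For $j\in\mathbb Z^m$
let $X_j$ be the Fourier multiplier in $y$ with symbol
$\chi_j(\eta)=\prod_i\chi(2^{-j_i}\eta_i)$. Given $F$, set
$$F_r(\la)=\psi(\la)\varphi(\la)^{-2}F(\la/r),\qquad r>0.$$

\begin{lem}\label{square}
Let $2<p<\infty$ and $q=(p/2)'$. Let $(Y_j)$ be either the family $(X_j)$ or the
single operator $I$. Suppose that
$$|F_r(rL)Y_jf|^2\le B^2\,\mathcal B_{r,j}|f|^2,\qquad f\in L^2,$$
where the $\mathcal B_{r,j}$ are positivity preserving symmetric operators with
$\|\sup_{r,j}\mathcal B_{r,j}h\|_q\le C_0\|h\|_q$ for $h\ge0$. Then
$\|F(L)\|_{p\to p}\le CC_0^{1/2}B$, where $C=C(m,p)$.
\end{lem}

\textbf{Proof.} For a family $(f_{r,j})$ write
$|f_\bullet|=(\sum_j\int|f_{r,j}|^2\,dr/r)^{1/2}$. Put
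$f_{r,j}=\varphi(rL)Y_jf$. The Hilbert space valued extension of \eqref{stein} and
the product Littlewood--Paley inequality in $y$ give
$\||f_\bullet|\|_v\le C\|f\|_v$ for $1<v<\infty$. The operators $Y_j$ commute with
$L$ and $\sum Y_j^3=I$. Hence
$$\ip{F(L)f}{f'}=\sum_j\int_0^\infty\ip{k_{r,j}}{f'_{r,j}}\frac{dr}r,\qquad
k_{r,j}=F_r(rL)Y_jf_{r,j}.$$
For $h\ge0$ with $\|h\|_q=1$,
$$\int|k_\bullet|^2h\le B^2\int|f_\bullet|^2\sup_{r,j}\mathcal B_{r,j}h
\le C_0B^2\||f_\bullet|\|_p^2 .$$
Thus $|\ip{F(L)f}{f'}|\le\||k_\bullet|\|_p\||f'_\bullet|\|_{p'}
\le CC_0^{1/2}B\|f\|_p\|f'\|_{p'}$. $\square$

\section{Proof of Theorem \ref{A}}

We shall dominate $\exp(ite^{-rL})$ by an average of products of Markov operators.
Let
$$\mathcal E_\rho f(x,y)=\tfrac12f(x,y)
+c_n\rho^{-n}\int_{\R^n}(1+|x-x'|/\rho)^{-n-1}f(x',y)\,dx',$$
where $c_n$ is chosen so that $\mathcal E_\rho1=1$. Define
$$\mathcal A_{r,T}=\frac1{m+1}\sum_{l=0}^m\sum_{k=0}^\infty2^{-k-1}\,
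\mathcal E_{T\sqrt r}\Big(\exp(-rL_{4^kT^2a})\,\mathcal E_{T\sqrt r}\Big)^l .$$
This is a symmetric Markov operator. The supremum of $\mathcal E_\rho|f|$ over
$\rho$ is controlled by the Hardy--Littlewood maximal function in $x$. Since the
constant in \eqref{stein} does not depend on the coefficient, we get
\begin{equation}\label{maxA}
\Big\|\sup_{r>0}\mathcal A_{r,T}|f|\Big\|_q\le C(n,m,q)\|f\|_q,
\qquad1<q<\infty,\quad T\ge1.
\end{equation}

\begin{pro}\label{dom}
There is $C=C(n,m)$ such that for all $t\in\R$, $r>0$, and $f\in L^2$,
$$|\exp(ite^{-rL})f|\le CT^\kappa\,\mathcal A_{r,T}|f|\qquad\text{a.e.}$$
\end{pro}

\textbf{Proof.} By dilation, complex conjugation, and density we may take $r=1$,
$t>0$, and $f\in C_c^\infty$.

\emph{Step 1: an exact expansion.} Call a sequence
$\beta=(\sigma_1,\dots,\sigma_l)$ with distinct marks \emph{reduced} if the set
$\mathcal Y$ of its terms satisfies $\piv\mathcal Y=\mathcal Y$. Then $1\le l\le m$.
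For reduced $\beta$ put
$$S_\beta=\Sigma_1+\dots+\Sigma_l,\qquad
Q^\beta_\eta(x,x')=\int_{\mathcal D(\mathcal Y)}e^{-\ip{\Sigma\eta}{\eta}}\,
\nu_{x,x'}(d\sigma).$$
The kernel $Q_\eta^\beta$ is real and symmetric, because $\nu_{x,x'}=\nu_{x',x}$.
Let $R^\beta_{\tau,\eta}$ be the kernel of $e^{i\tau Q^\beta_\eta}-I$. Define
$$\Lambda(z,dx)=\delta_z(dx)+dx,\qquad
u^\beta_{\tau,\eta}(z,x)=
\begin{cases}1,&z=x,\\R^\beta_{\tau,\eta}(z,x),&z\ne x.\end{cases}$$
Then $e^{i\tau Q^\beta_\eta}$ is integration against
$u^\beta_{\tau,\eta}(z,x)\Lambda(z,dx)$.

Let $h$ be a bounded function on $\R^n$ and $k\ge1$. By \eqref{FK}, $P_\eta^kh$ is
an integral over chains of $k$ steps, each of which carries a marked matrix. The
marks are almost surely distinct. We sort the chains according to the positions of
the selected steps. Suppose that there are $l$ of them, forming the sequence
$\beta$, and that they cut the remaining steps into blocks of lengths
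$k_0,\dots,k_l\ge0$.

By Lemma \ref{pivot}(a), this happens exactly when $\beta$ is reduced and each
remaining step, separately, lies in $\mathcal D(\mathcal Y)$. Integrating out the
$j$-th block therefore produces $(Q^\beta_\eta)^{k_j}$, while the selected steps
contribute $e^{-\ip{S_\beta\eta}{\eta}}$. Multiply by $(it)^k/k!$, sum over $k$,
and use
$$\frac{(it)^k}{k!}=i^l\int_{t_0+\dots+t_l=t,\ t_j\ge0}\
\prod_{j=0}^l\frac{(it_j)^{k_j}}{k_j!}\,dt_1\cdots dt_l,
\qquad k=l+\sum_jk_j.$$
All the series converge absolutely, since the total mass of the chains of length
$k$ from a given point is $1$. We obtain
\begin{equation}\label{dyson}
e^{itP_\eta}h(z_0)-h(z_0)=\sum_{l=1}^mi^l\int\Phi(\eta)\,h(x_{l+1})\,d\Theta_l,
\end{equation}
where
\begin{align*}
\Phi(\eta)&=\mathbf 1_{\{\beta\text{ reduced}\}}\,e^{-\ip{S_\beta\eta}{\eta}}
\prod_{j=0}^lu^\beta_{t_j,\eta}(z_j,x_{j+1}),\\
d\Theta_l&=dt_1\cdots dt_l\ \Lambda(z_0,dx_1)
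\prod_{j=1}^l\Big(dz_j\ \nu_{x_j,z_j}(d\sigma_j)\ \Lambda(z_j,dx_{j+1})\Big),
\end{align*}
and $(t_0,\dots,t_l)$ ranges over the simplex above. The measure $\Theta_l$ does
not depend on $\eta$.

\emph{Step 2: the Fourier transform of $\Phi$.} Fix all the variables of
integration, with $\beta$ reduced. Write $S=S_\beta$ and $\eta=S^{-1/2}\eta'$. By
Lemma \ref{pivot}(b), each $\Sigma$ that occurs in $Q^\beta$ satisfies
$S^{-1/2}\Sigma S^{-1/2}\le4^mI$. Hence \eqref{hyp} holds for $Q^\beta$ in the
variable $\eta'\in\R^m$, with constants depending only on $m$ and $\alpha$. Put
$$e_T(z,x)=\begin{cases}1,&z=x,\\T^2(1+|z-x|/T)^{-n-1},&z\ne x,\end{cases}
\qquad E=\prod_{j=0}^le_T(z_j,x_{j+1}).$$
Since $0\le t_j\le T$, \eqref{point} and the Leibniz rule give
$$|\partial_{\eta'}^\alpha\Phi|\le C_\alpha T^{|\alpha|}e^{-|\eta'|^2/2}E.$$
Integrating by parts, we bound the inverse Fourier transform of $\Phi$ by
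\begin{equation}\label{gauss}
CE\,(\det S)^{-1/2}\big(1+|S^{-1/2}y|/T\big)^{-m-1}
\le C'E\,T^m\sum_{k\ge0}2^{-k}\gamma_{4^kT^2S}(y).
\end{equation}
To see the last inequality, keep only the least $k$ with $|S^{-1/2}y|\le2^kT$.

\emph{Step 3: summation.} Apply \eqref{dyson} to $h=\mathcal F_yf(\cdot,\eta)$,
invert the Fourier transform, and insert \eqref{gauss}. The integrand is now
nonnegative, so we may drop the restriction to reduced $\beta$. We have
$$\gamma_{\rho S}=\gamma_{\rho\Sigma_1}*\dots*\gamma_{\rho\Sigma_l},
\qquad\rho=4^kT^2.$$
By \eqref{heat}, the integration in $(z_j,\sigma_j)$ therefore yields the operator
$e^{-L_{\rho a}}$. Each of the $l+1$ kernels $e_T(z,x)\Lambda(z,dx)$ is dominated
by $CT^{n+2}\mathcal E_T$, and the simplex has volume at most $T^m$. Altogether,
$$|\exp(ite^{-L})f-f|\le CT^{2m+(m+1)(n+2)}\sum_{l=1}^m\sum_{k\ge0}2^{-k}
\mathcal E_T\big(e^{-L_{4^kT^2a}}\mathcal E_T\big)^l|f|.$$
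Finally, $|f|\le2\mathcal E_T|f|$, which is covered by the term $l=0$ of
$\mathcal A_{1,T}$. $\square$

\medskip
\textbf{Proof of Theorem \ref{A}.} Let $F$ be supported in $[-4,4]$. Put
$G(\mu)=F(-\log\mu)$ for $\mu>0$ and $G(\mu)=0$ otherwise. Then
$\|G\|_{W^s_2}\le C\|F\|_{W^s_2}$ and $F(rL)=G(e^{-rL})$. Fourier inversion and
Proposition \ref{dom} give
\begin{equation}\label{inv}
|F(rL)f|\le C\int_\R|\widehat G(t)|\,T^\kappa\mathcal A_{r,T}|f|\,dt.
\end{equation}
Since $s>\kappa+1/2$, we have $\int|\widehat G|T^\kappa\,dt\le C\|F\|_{W^s_2}$. The
operators $\mathcal A_{r,T}$ are contractions on $L^1$ and satisfy \eqref{maxA}, so
(a) follows.

For (b), apply \eqref{inv} to $F_r$. The Schwarz inequality and the bound
$(\mathcal A_{r,T}|f|)^2\le\mathcal A_{r,T}|f|^2$ yield
$$|F_r(rL)f|^2\le C\|F\|_{2,s}^2\,\mathcal B_r|f|^2,\qquad
\mathcal B_r=\int_\R T^{-2(s-\kappa)}\mathcal A_{r,T}\,dt.$$
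As $2(s-\kappa)>1$, \eqref{maxA} shows that Lemma \ref{square} applies with
$Y_j=I$. This proves (b) for $p>2$. The case $p=2$ is the spectral theorem, and
$p<2$ follows by duality. $\square$

\section{Proof of Theorem \ref{B}}

Assume first that $s>d/2$, and fix $b\in(d/2,s)$. Let $\mathcal B_{r,j}$ be
convolution with
$$r^{-n/2}2^{j_1+\dots+j_m}
\big(1+r^{-1/2}|x|+|(2^{j_1}y_1,\dots,2^{j_m}y_m)|\big)^{-2b}.$$

\begin{lem}\label{diagl}
Assume \eqref{diag}. If $F\in C^s$ is supported in $[1/2,2]$, then
$$|F(rL)X_jf|^2\le C\|F\|_{C^s}^2\,\mathcal B_{r,j}|f|^2,
\qquad r>0,\ j\in\mathbb Z^m.$$
\end{lem}

\textbf{Proof.} Rescaling $x$ by $\sqrt r$ and $y_i$ by $2^{-j_i}$ turns $X_j$ into
$X_0$, and $rL_a$ into the operator with the coefficient
$(r2^{j_i+j_k}a_{ik}(\sqrt r\,x))_{i,k}$. This coefficient again satisfies
\eqref{diag}, so we may take $r=1$ and $j=0$.

Let $U=\{\eta:1/4<|\eta_i|<4\text{ for all }i\}$. Condition \eqref{diag} is
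inherited by the matrices $\Sigma$ in \eqref{FK}. Hence on $U$
$$|\partial_\eta^\alpha e^{-\ip{\Sigma\eta}{\eta}}|
\le C_\alpha(1+\operatorname{tr}\Sigma)^{|\alpha|}
e^{-c_0\operatorname{tr}\Sigma/16}\le C_\alpha',$$
and Lemma \ref{unit} applies to $Q_\eta=P_\eta$. For a bounded function $G$ put
$$K_G(x,x',y)=(2\pi)^{-m}\int\chi_0(\eta)\,[P_\eta G(P_\eta)](x,x')\,
e^{i\ip{y}{\eta}}\,d\eta.$$
Fix $x$, let $\varpi=1+|x-x'|+|y|$, and take norms in $L^2(dx'\,dy)$. Plancherel's
theorem in $y$ gives
\begin{equation}\label{two}
\|K_G\|_2\le C\|G\|_\infty,\qquad
\|\varpi^NK_G\|_2\le C_N\int|\widehat G(t)|\,T^N\,dt,\quad N\in\mathbb N.
\end{equation}
The first bound comes from the spectral theorem and
$\|P_\eta(\cdot,x)\|_2\le\|g\|_2$. The second comes from Fourier inversion and
\eqref{row}.

Take $G(\mu)=\mu^{-1}F(-\log\mu)$ for $\mu>0$ and $G(\mu)=0$ otherwise. Then
$K_G(x,x',y-y')$ is the kernel of $F(L)X_0$. Let $G=\sum_{\ell\ge0}G_\ell$ be a
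Littlewood--Paley decomposition, with $\widehat G_\ell$ supported in
$|t|\le2^{\ell+1}$. Since $G$ has fixed compact support,
$$\|G_\ell\|_\infty+\|G_\ell\|_2\le C2^{-\ell s}\|F\|_{C^s}.$$
For $G_\ell$, the integral in \eqref{two} is at most
$C2^{\ell(N+1/2)}\|G_\ell\|_2$. We remove the extra half derivative by
interpolation. For $N>b$, H\"older's inequality gives
$$\|\varpi^bK_{G_\ell}\|_2
\le\|K_{G_\ell}\|_2^{1-b/N}\|\varpi^NK_{G_\ell}\|_2^{b/N}
\le C2^{\ell(b+b/(2N)-s)}\|F\|_{C^s}.$$
This is summable when $N$ is large. Thus $\|\varpi^bK_G\|_2\le C\|F\|_{C^s}$
uniformly in $x$, and the Schwarz inequality finishes the proof. $\square$

\medskip
Since $2b>d$, the function $\sup_{r,j}\mathcal B_{r,j}h$ is controlled by the
composition of the Hardy--Littlewood maximal operators in $x,y_1,\dots,y_m$.
Lemma \ref{diagl} for $F_r$, Lemma \ref{square}, and duality give
\begin{equation}\label{allp}
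\|F(L)\|_{p_0\to p_0}\le C\|F\|_{\infty,s_0},\qquad1<p_0<\infty,\quad s_0>d/2.
\end{equation}

Now let $p\ne2$ and $s>d|1/p-1/2|$. By \eqref{allp} we may assume $s\le d/2$. A
Littlewood--Paley decomposition of $F\circ\exp$ gives $F=\sum_{\ell\ge0}F^\ell$
with
$$\|F^\ell\|_\infty\le C2^{-\ell s}\|F\|_{\infty,s},\qquad
\|F^\ell\|_{\infty,s_0}\le C2^{\ell(s_0-s)}\|F\|_{\infty,s}.$$
Write $1/p=(1-\theta)/2+\theta/p_0$. If $p_0$ is close to $1$ or $\infty$ and $s_0$
is close to $d/2$, then $0<\theta<1$ and $\theta s_0<s$. The Riesz--Thorin theorem
gives $\|F^\ell(L)\|_{p\to p}\le C2^{\ell(\theta s_0-s)}\|F\|_{\infty,s}$, and we
sum over $\ell$. $\square$

\section{Proof of Theorem \ref{C}}

Here $n,m\ge2$, and \eqref{reg} is no longer assumed. Let $\eps$ be a small power
of $1/2$ and put $w=1+(1+i\eps)^2$. Choose $\phi_0\in C_c^\infty(1,3)$ equal to $1$
on $[3/2,5/2]$, and set $F_\eps(\la)=\phi_0(\la)/(\la-w)$. Then
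\begin{equation}\label{Feps}
\|F_\eps\|_{W^s_2}\le C_s\eps^{-s-1/2},\qquad s\ge0.
\end{equation}
On $[0,\infty)$ we can write $(1-\phi_0(\la))/(\la-w)=\sum_{k\ge0}F^k(2^{-k}\la)$,
where $F^k$ is supported in $[-4,4]$ and $\|F^k\|_{W_2^{\kappa+1}}\le C2^{-k}$
uniformly in $\eps$. By Theorem \ref{A}, for every $a$,
\begin{equation}\label{res}
\|(L_a-w)^{-1}\|_{1\to1}\le\|F_\eps(L_a)\|_{1\to1}+C.
\end{equation}
Let $B$ be the supremum of the left side over all smooth compactly supported
coefficients $a\le I$. It is finite, again by Theorem \ref{A}.

\begin{lem}\label{low}
There is $c=c(n,m)>0$ such that $B\ge c\,\eps^{-m(n+1)/2}$ for small $\eps$.
\end{lem}

\textbf{Proof.} Throughout, $f$ is a bounded probability density supported in the
unit ball of $\R^n$.

\emph{Step 1: separating subspaces.} Let $K\ge m$ and $v_k=(1,k,\dots,k^{m-1})$ for
$k=0,\dots,K$. Any $m$ of these vectors are linearly independent. Let
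$O_0,\dots,O_K\subset\R^n$ be finite unions of open balls. Take
$$a(x)=\sum_kb_k(x)\,v_kv_k^{\top},$$
where $0\le b_k\in C_c^\infty$, $\{b_k>0\}=O_k$, and the $b_k$ are so small that
$a\le I$.

For $J\subset\{0,\dots,K\}$ let $\mathcal H_J$ be the space of functions in
$H^1(\R^n)$ that vanish a.e.\ on $\bigcup_{k\notin J}O_k$. Let
$R_Jf\in\mathcal H_J$ be the unique solution $u$ of
\begin{equation}\label{weak}
\int(\nabla u\cdot\nabla\phi-wu\phi)=\int f\phi,\qquad\phi\in\mathcal H_J.
\end{equation}
Put $A_J=\sum_{J'\subset J}(-1)^{|J|-|J'|}R_{J'}f$. We claim that
\begin{equation}\label{alt}
\sum_{|J|=m-1}\|A_J\|_1\le B.
\end{equation}

Let $\mu$ be a weak$^*$ cluster point of $(L-w)^{-1}(f\otimes\gamma_{\delta I})$ as
$\delta\to0$. It is a measure on $\R^n\times\R^m$ of norm at most $B$, and for
$h\in C_c(\R^n)$
$$\int h(x)e^{-i\ip{y}{\eta}}\,d\mu=\int h\,(H_\eta-w)^{-1}f\,dx.$$
Let $W\subsetneq\R^m$ be a subspace and $J(W)=\{k:v_k\in W\}$, so that
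$|J(W)|\le m-1$. Put $\eta=\rho\theta$, average over $\theta\in W^\perp$ against a
centred Gaussian, and let $\rho\to\infty$. The left side tends to
$\int_{\R^n\times W}h\,d\mu$.

For almost every $\theta\in W^\perp$ we have $\ip{v_k}{\theta}\ne0$ exactly when
$k\notin J(W)$. For such $\theta$ the functions
$u_\rho=(H_{\rho\theta}-w)^{-1}f$ are bounded in $H^1$, and
$\rho^2\int b_k|u_\rho|^2$ is bounded for $k\notin J(W)$. Every weak limit thus
lies in $\mathcal H_{J(W)}$ and solves \eqref{weak}. By dominated convergence,
\begin{equation}\label{mass}
\mu(dx\times W)=R_{J(W)}f\,dx=\sum_{J\subset J(W)}A_J\,dx.
\end{equation}

For $|J|\le m-1$ let $W_J=\operatorname{span}\{v_k:k\in J\}$. These subspaces are
distinct, and $W_J\subset W$ if and only if $J\subset J(W)$. Let $\mathcal L$
consist of all their intersections. For $W\in\mathcal L$ let $W^\circ$ be $W$ minus
the members of $\mathcal L$ properly contained in it. The sets $W^\circ$ are
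disjoint, and $W$ is the union of the sets $(W')^\circ$ with $W'\subset W$.
Induction on $\dim W$ in \eqref{mass} shows that $\mu(dx\times W^\circ)$ equals
$A_J\,dx$ if $W=W_J$, and vanishes for all other $W\in\mathcal L$. This proves
\eqref{alt}.

\emph{Step 2: replacing obstacles by potentials.} We follow \cite{CM}. Let
$D_0,\dots,D_K$ be finite unions of dyadic cubes, with disjoint interiors. Divide
them into dyadic cells of small side $\tau$. In each cell take the concentric ball
whose Dirichlet capacity relative to the inscribed ball equals $\tau^n$. Such a
ball exists because $n\ge2$. Let $O_k$ be the union of these small balls in $D_k$.
We claim that, as $\tau\to0$,
\begin{equation}\label{ice}
u_\tau:=R_Jf\rightharpoonup(-\Delta+\mathbf 1_D-w)^{-1}f
\quad\text{in }H^1,\qquad D=\bigcup_{k\notin J}D_k.
\end{equation}

The $u_\tau$ are bounded in $H^1$. Let $u$ be a weak limit along a subsequence, so
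that $u_\tau\to u$ in $L^2_{\rm loc}$. Let $\omega_\tau$ vanish on the small balls
in $D$, be harmonic between each of them and the corresponding inscribed sphere,
and equal $1$ elsewhere. Then $0\le\omega_\tau\le1$ and
$\|\nabla\omega_\tau\|_2^2=|D|$. Poincar\'e's inequality gives
$\|1-\omega_\tau\|_2\le C\tau$, whence $\nabla\omega_\tau\rightharpoonup0$ in $L^2$.
For $\phi\in C_c^\infty$,
$$\int\nabla u_\tau\cdot\nabla(\omega_\tau\phi)
=\int\omega_\tau\nabla u_\tau\cdot\nabla\phi
-\int u_\tau\nabla\omega_\tau\cdot\nabla\phi
+\int\nabla\omega_\tau\cdot\nabla(u_\tau\phi).$$
The first term tends to $\int\nabla u\cdot\nabla\phi$ and the second to $0$. By
Green's formula, the third is $\tau^n$ times the sum of the means of $u_\tau\phi$
over the inscribed spheres. The trace and Poincar\'e inequalities in each cell show
that it equals $\int_Du_\tau\phi+O(\tau)$. Testing \eqref{weak} with
$\omega_\tau\phi$ now gives $(-\Delta+\mathbf 1_D-w)u=f$, which proves \eqref{ice}.

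\emph{Step 3: multiple scattering.} Let $A$ be a large integer, to be chosen in
terms of $n$ and $m$, and put
$$\Gamma_i=\eps^{-1}\big(iAe_1+[0,1]^n\big),\qquad i=1,\dots,m.$$
Let $D_1,\dots,D_K$ be the dyadic cubes of small side $\delta$ that fill
$\Gamma_1,\dots,\Gamma_{m-1}$, and let $D_0$ be the rest of a large cube. In
\eqref{alt} keep only those sets $J\subset\{1,\dots,K\}$ that contain exactly one
cube from each of $\Gamma_1,\dots,\Gamma_{m-1}$. Let $\tau\to0$, and then let the
large cube exhaust $\R^n$. By \eqref{ice} and weak lower semicontinuity,
\begin{equation}\label{alt2}
\sum_J\Big\|\sum_{J'\subset J}(-1)^{|J|-|J'|}
\Big(-\Delta+1-w-\sum_{k\in J'}\mathbf 1_{D_k}\Big)^{-1}f
\Big\|_{L^1(\Gamma_m)}\le B.
\end{equation}

Let $\mathcal G$ denote both $(-\Delta+1-w)^{-1}$ and its convolution kernel. As an
operator on $L^\infty$ or $L^2$, $\mathbf 1_{D_k}\mathcal G\mathbf 1_{D_k}$ has
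norm $O(\delta)$. If $k,k'\in J$ are distinct, then
$\mathbf 1_{D_{k'}}\mathcal G\mathbf 1_{D_k}$ has norm $O(\delta^n)$, and so does
$\mathbf 1_{\Gamma_m}\mathcal G\mathbf 1_{D_k}$ on $L^\infty$. These constants may
depend on $\eps$ and $A$. For small $\delta$ we can therefore expand the resolvents
in \eqref{alt2} into Neumann series of words
$$\mathcal G\mathbf 1_{D_{k_1}}\mathcal G\cdots\mathbf 1_{D_{k_N}}\mathcal Gf.$$
The alternating sum retains exactly the words that use every index in $J$. On
$\Gamma_m$ such a word is bounded by $C^N\delta^{n(m-1)}\delta^{N-m+1}$. There are
$O(\delta^{-n(m-1)})$ sets $J$, so the words with $N\ge m$ contribute $O(\delta)$
to \eqref{alt2}. The words with $N=m-1$ give Riemann sums. Letting $\delta\to0$,
and then letting $f$ tend to the Dirac mass at $x_0=0$, we get
\begin{equation}\label{perm}
\int_{\Gamma_1\times\dots\times\Gamma_m}
\Big|\sum_\pi\prod_{i=1}^m\mathcal G(x_{\pi(i)}-x_{\pi(i-1)})\Big|
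\,dx_1\cdots dx_m\le B,
\end{equation}
where $\pi$ runs over the permutations of $\{0,\dots,m\}$ that fix $0$ and $m$.

Since $w-1=(1+i\eps)^2$, the asymptotics of the Hankel function
$H^{(1)}_{n/2-1}$ give
$$|\mathcal G(x)|\approx|x|^{-(n-1)/2}e^{-\eps|x|}$$
for large $|x|$, uniformly in small $\eps$. On the domain of integration
$\eps|x_i-x_{i'}|=A|i-i'|+O(1)$. The sum $\sum_i|\pi(i)-\pi(i-1)|$ equals $m$ for
the identity and is at least $m+2$ for every other $\pi$. Hence each other term is
at most $Ce^{-2A}$ times the identity term, with $C=C(n,m)$. Fix $A$ so large that
the identity term dominates. Then the integrand in \eqref{perm} is at least
$c\,\eps^{m(n-1)/2}$ on a set of measure $\eps^{-mn}$, and the lemma follows.
$\square$

\medskip
\textbf{Proof of Theorem \ref{C}.} By Lemma \ref{low} and \eqref{res}, for each
small $\eps=2^{-j}$ there is a smooth compactly supported coefficient $a_j\le I$
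with
$$\|F_\eps(L_{a_j})\|_{1\to1}\ge c'\eps^{-m(n+1)/2}.$$
Choose a sequence $j(i)$ that takes each of these values $j$ infinitely often. Put
$a=\sum_ia_{j(i)}(\cdot-x_i)$, where the points $x_i$ are so far apart that the
supports are disjoint and $a(\cdot+x_i)=a_{j(i)}$ on the ball $B(0,i)$. Then $a$ is
smooth and $0\le a\le I$.

Each $a_j$ is a bounded pointwise limit of translates of $a$. Hence
$F_\eps(L_{a_j})$ is a strong limit in $L^2$ of conjugates of $F_\eps(L_a)$ by
translations, and so
$$\|F_\eps(L_a)\|_{1\to1}\ge\|F_\eps(L_{a_j})\|_{1\to1}\ge c'\eps^{-m(n+1)/2}.$$
In view of \eqref{Feps}, the estimate in Theorem \ref{C} forces
$s+1/2\ge m(n+1)/2$. $\square$

\end{document}
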